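# The Main Cubioid and the closure of the Principal Hyperbolic Domain

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Main Cubioid consists of the cubic polynomials that satisfy the known necessary conditions for lying in the closure of the Principal Hyperbolic Domain. We prove that it equals this closure, as conjectured by Blokh, Oversteegen, Ptacek and Timorin. In every degree, we show that a polynomial without parabolic cycles lies in the polynomially convex hull of the closure if and only if its Julia set is connected and has no repelling periodic cutpoints.

## 1. Introduction

### 1.1. Motivation

Monic centered polynomials of degree $d\ge 2$ form a space $\mathbb C^{d-1}$. The *Principal Hyperbolic Domain* $\mathrm{PHD}_d$ consists of those whose critical points all lie in the immediate basin of one attracting fixed point. One would like to recognize the limits of such polynomials from their dynamics alone. For $d=2$, the limits are exactly the polynomials with a non-repelling fixed point. For $d\ge3$, this condition is not sufficient.

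Several parts of $\overline{\mathrm{PHD}}_d$ are understood. Roesch [Roe07], extending work of Faught, described slices with a fixed critical point. Petersen and Tan Lei [PT09] found dynamical coordinates on $\mathrm{PHD}_3$, and Zakeri [Zak99] studied cubic Siegel slices of bounded type. In higher degrees, Luo [Luo] classified the geometrically finite boundary maps combinatorially. Cao, Wang and Yin [CWY25] proved rigidity for boundary maps with an attracting or parabolic fixed point. Much less is known when the fixed point is neutral with an arbitrary irrational rotation number.

### 1.2. The cubioid

We write $J_f$ and $K_f$ for the Julia set and the filled Julia set of $f$.

**Theorem A** ([BOPT14]). *If $f\in\overline{\mathrm{PHD}}_d$, then $J_f$ is connected and has no repelling periodic cutpoints. Moreover, $f$ has a non-repelling fixed point, and at most one of its non-repelling periodic points has multiplier different from $1$.*

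**Definition 1.1.** The *Main Cubioid* $\mathrm{CU}$ is the set of cubic polynomials satisfying the conclusions of Theorem A.

Blokh, Oversteegen, Ptacek and Timorin classified the laminations associated with $\mathrm{CU}$ in [BOPT16a]. In [BOPT14] they conjectured that $\mathrm{CU}=\overline{\mathrm{PHD}}_3$.

To state the best earlier results, fix $|\lambda|\le1$ and let $\mathcal F_\lambda$ be the plane of polynomials $\lambda z+bz^2+z^3$. Let $\mathcal P_\lambda\subset\mathcal F_\lambda$ consist of those conjugate to elements of $\overline{\mathrm{PHD}}_3$. Let $\mathcal{CU}_\lambda\subset\mathcal F_\lambda$ consist of those conjugate to elements of $\mathrm{CU}$ whose non-repelling periodic points other than $0$ have multiplier $1$. An *invariant line field* on $J_f$ is a measurable Beltrami coefficient $\mu=f^*\mu$ that has modulus one on a subset of $J_f$ of positive area and vanishes elsewhere.

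**Theorem B.**

1. ([BOT22, Theorem 1.10]) *The set $\mathcal{CU}_\lambda$ is the union of $\mathcal P_\lambda$ and the bounded components of $\mathcal F_\lambda\setminus\mathcal P_\lambda$.*
2. ([BOPT18]) *If $f$ lies in such a component, then either a critical orbit enters a Siegel disk around $0$, or $J_f$ carries an invariant line field.*
3. ([BCOT21]) *If $f\in\mathcal{CU}_\lambda$ and a critical orbit enters a Siegel disk around $0$, then $f\in\mathcal P_\lambda$.*

### 1.3. Main results

The *polynomially convex hull* $\widehat S$ of a compact set $S\subset\mathbb C^{d-1}$ consists of all $x$ such that $|\Pi(x)|\le\max_S|\Pi|$ for every polynomial function $\Pi$.

**Main Theorem.**

1. *We have $\mathrm{CU}=\overline{\mathrm{PHD}}_3$.*
2. *Let $f$ be a polynomial of any degree $d\ge2$ without parabolic cycles. Then $f$ lies in the polynomially convex hull of $\overline{\mathrm{PHD}}_d$ if and only if $J_f$ is connected and has no repelling periodic cutpoints.*

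For $d\ge4$, we do not know whether the hull in part (2) can be replaced with the closure itself. Proposition 3.3 and the next corollary give cases in which it can.

**Corollary 1.2.** *Suppose that $K_f$ has zero area. Then $f\in\overline{\mathrm{PHD}}_d$ if and only if $J_f$ is connected and has no repelling periodic cutpoints.*

For part (1), we must exclude the line fields left open by Theorem B. Our argument does not become shorter for cubics, so we give it in all degrees.

**Theorem 1.3.** *The Julia set of a polynomial carries no invariant line field.*

This is the polynomial case of the no invariant line fields conjecture; see [McM94]. Earlier cases, such as [McM94, She03, KS09], rest on geometric bounds that are not available for general neutral points. Cubic Cremer slices are proposed as a test case in [DLZ26, §1.8.2].

As in the work of McMullen and Shen, we blow up a line field at a Lebesgue point. In place of geometric bounds, we use the fact that $f^n$ has at most $(d-1)n$ critical values. A counting lemma of Benjamini and Schramm [BS01] then shows that few of them are visible near most points of an orbit, unless some iterate is close to the identity there. We exclude the latter possibility by studying returns that are close to translations. This step is inspired by Sullivan's argument for Kleinian groups [Sul81] and by Pérez-Marco's quasi-invariant curves.

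Section 2 contains the counting lemmas. Part (2) of the Main Theorem and Corollary 1.2 are proved in Section 3, which is independent of the later sections. Section 4 studies limits of iterates in the presence of a line field, and Section 5 deals with iterates close to the identity. In Section 6 we prove Theorem 1.3 and part (1).

## 2. Preliminaries

Let $D(z,r)$ be the open disk with center $z$ and radius $r$, and let $G_f$ be the Green function of $K_f$. The *chart* $(w,r)$, where $r\in\mathbb C\setminus\{0\}$, is the coordinate $\zeta=(z-w)/r$. When $r>0$, we also regard $(w,r)$ as a point of the hyperbolic upper half-space $\mathbb H^3$. We pass to subsequences without mention. The letter $C$ denotes constants independent of the index of the sequence at hand.

### 2.1. Normal families

We use Koebe's theorems freely, as well as the following two standard facts.

**(N1)** Holomorphic functions on a domain that have uniformly bounded valence on each compact subset, and are uniformly bounded on some disk, are locally uniformly bounded (Montel).

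**(N2)** Suppose that polynomials $P_n$ converge near a point to a non-constant function $P$, and that their critical values accumulate in $\mathbb C$ only on a closed set $V$. After a diagonal extraction, there is a largest domain $\Omega$ containing that point on which the $P_n$ are locally bounded. They converge on $\Omega$, which is simply connected by the maximum principle. *Every local inverse of $P$ continues along every path in $\mathbb C\setminus V$, with values in $\Omega$.* To see this, apply Koebe's distortion theorem to the inverse branches of $P_n$.

### 2.2. Finite sets at all scales

The next lemma is a form of [BS01, Lemma 2.3].

**Lemma 2.1.** *To every finite set $V\subset\mathbb C$ and integer $s\ge1$ one can assign a set $B_s(V)\subset\mathbb H^3$ of at most $C|V|/s$ points, with the following property. View finite sets $V_n$ in charts $x_n\in\mathbb H^3$. Suppose that, for two distinct points of $\mathbb C$, every neighborhood of either point contains more than $4(s-1)$ points of $V_n$ for all large $n$. Then $\limsup\operatorname{dist}(x_n,B_s(V_n))$ is bounded in terms of these two points only.*

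*Proof.* Fix finitely many shifted dyadic grids such that every disk lies in a square of comparable size from one of them. Call a square *heavy* if it contains at least $s$ points of $V$, and *branching* if it has at least two heavy children. In one grid, $m$ branching squares yield more than $m$ disjoint heavy squares, so $m<|V|/s$. Let $B_s(V)$ consist of the pairs (center, side) of all branching squares.

In the chart $x_n$, take a square of bounded size containing a fixed disk around both points. In the same grid, each point gives a heavy square of definite size, and these two squares can be chosen disjoint. Their smallest common ancestor is branching. ∎

A finite family in $\mathbb H^3$ has *multiplicity* at most $m$ if every unit ball contains at most $m$ of its members.

**Corollary 2.2.** *Let $X_n$ be non-empty finite families of bounded multiplicity, and let $|V_n|\le C|X_n|$. Then there are $x_n\in X_n$ such that, in the charts $x_n$, a subsequence of $V_n$ accumulates only on a closed countable subset of $\mathbb C$.*

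*Proof.* At most $C(R)|X_n|/s$ members of $X_n$ lie within distance $R$ of $B_s(V_n)$. For $R=1,2,\dots$, choose $s(R)$ making this number less than $2^{-R}|X_n|$. Choose $x_n$ outside all these exceptional sets.

We may assume that the number of points of $V_n$ in each rational disk has a finite or infinite limit. By Lemma 2.1, at most one point of $\mathbb C$ has only neighborhoods with infinite limit. Every other point has a neighborhood containing finitely many accumulation points. ∎

**Lemma 2.3.** *Let $p$ be a nonlinear polynomial with at most $N$ critical values. Let $R(z)$ be the largest radius such that $p$ is univalent on $D(z,R(z))$. The points $(z,R(z))\in\mathbb H^3$ with*
$$|p(z)-z|\le R(z),\qquad 1/2\le|p'(z)|\le2$$
*can be covered by $CN$ unit balls, where $C$ is absolute.*

*Proof.* Let $V$ be the set of critical values. Take any sequence of polynomials and of such points whose distance from $B_1(V)$ tends to infinity. Read $p$ in the chart $(z,R(z))$. By Lemma 2.1, the critical values accumulate on at most one point $v$.

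By (N2), the limit $P$ is a covering over $\mathbb C\setminus\{v\}$. Hence $\Omega$ is not hyperbolic, so $\Omega=\mathbb C$. The map $P$ is not affine, by the definition of $R(z)$. Thus $v$ really is an accumulation point, and $P$ is either $v+e^{a\zeta+b}$ or $v+(a\zeta+b)^m$ with $m\ge2$.

By compactness, each of our points that is sufficiently far from $B_1(V)$ has a critical value in $D(z,CR(z))$. Assign the point to that value. Two points assigned to the same value have comparable radii. Otherwise the limit in the larger chart would satisfy $P(v)=v$ and $|P'(v)|\ge1/2$, which is impossible for the maps above. So each critical value accounts for a set of bounded diameter. The remaining points lie within a bounded distance of $B_1(V)$. ∎

### 2.3. Polynomial-like restrictions

Let $g$ have degree $d$ and connected Julia set. A repelling periodic point is a cutpoint of $J_g$ if and only if at least two periodic rays land at it [McM94, §6.1]. We need three further results.

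**(P1)** ([BOPT16b, Theorem B]) Let $Y$ be a full invariant continuum that is a component of $g^{-1}(g(Y))$ and contains no attracting or parabolic points. Then $Y$ is the filled Julia set of a polynomial-like restriction of $g$.

**(P2)** ([RY22]; see also [CWY25, §2]) The immediate basin $A$ of an attracting fixed point is a Jordan domain. The set $K_g\setminus A$ is a disjoint union of limbs, one attached at each $x\in\partial A$. If the limb at $x$ is trivial, then one ray lands at $x$. Otherwise two rays landing at $x$ separate it from $A$, and the limb at some $g^n(x)$ contains a critical point.

**(P3)** ([BOT22, Theorem 1.9]) Let $g:U_1\to U_0$ be polynomial-like with filled Julia set $K^*$. Consider a cycle of pairs of periodic rays, where each pair lands at a point of $K^*$ and bounds a wedge disjoint from $K^*$. Its period is at most $\log d/(\pi\operatorname{mod}(U_0\setminus\overline U_1))$.

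## 3. The hull of the Principal Hyperbolic Domain

It is convenient to mark a fixed point and the critical points. We identify $c\in\mathbb C^{d-1}$ with
$$g(z)=d\int_0^z\prod_{j}(u-c_j)\,du,$$
and put $\lambda=g'(0)$ and $v_j=g(c_j)$. Centering is a polynomial map from this space onto the space of monic centered polynomials.

The connectedness locus $\mathcal C$ is compact [BH88]. It is polynomially convex, being defined by bounds on the polynomials $g^n(c_j)$. Let $Z\subset\mathcal C$ consist of the maps without repelling periodic cutpoints. Put $\mathcal C_1=\mathcal C\cap\{|\lambda|\le1\}$. When $|\lambda|<1$, let $A(g)$ be the immediate basin of $0$. Finally, let $\mathcal H$ be the set where $A(g)$ contains all critical points, or equivalently all critical values.

### 3.1. Extreme polynomials

**Lemma 3.1.** *The set $Z$ is compact. Let $S\subset\mathcal C$ be compact, and let $f\in\widehat S$ have no parabolic cycles. If $S\subset Z$, then $f\in Z$. If $f\in Z$, then $f\in\widehat{S\cap Z}$. The same holds in the space of monic centered polynomials.*

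*Proof.* Take two distinct angles fixed under multiplication by $d^n$. Let $E\subset\mathcal C$ be the set where their rays land at a common repelling point. Such landings are stable [GM93, Lemma B.1], so $E$ is open in $\mathcal C$. The set $Z$ is obtained by removing countably many such sets, and hence is compact.

Let $\Delta_n$ be the discriminant of $g^n(z)-z$. Where $\Delta_n\ne0$, both rays land at repelling points. Hence $E$ is open and closed in $\mathcal C\cap\{\Delta_n\ne0\}$. It splits $\widehat S\cap\{\Delta_n\neq0\}$ into two relatively open parts. Let $T$ be the part containing $f$.

The polynomial $\Delta_n$ vanishes on the boundary of $T$ in $\widehat S$. Rossi's local maximum principle (see [Sto07]) therefore gives
$$|\Pi^m\Delta_n|(f)\le\sup_{T\cap S}|\Pi^m\Delta_n|$$
for every polynomial $\Pi$ and every $m$. Thus $T\cap S\ne\varnothing$ and $|\Pi(f)|\le\sup_{T\cap S}|\Pi|$.

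If $f\in E$, it follows that $S$ meets $E$. If $f\notin E$, it follows that $f\in\widehat{S\setminus E}$. To finish, remove the sets $E$ one at a time, and note that hulls commute with decreasing intersections of compact sets. ∎

**Definition 3.2.** A polynomial $f\in\mathcal C_1$ is *extreme* if $f\notin\widehat S$ for every compact set $S\subset\mathcal C_1\setminus\{f\}$.

**Proposition 3.3.** *An extreme polynomial $f\in Z$ without parabolic cycles belongs to $\overline{\mathcal H}$.*

The proof occupies Subsections 3.2 and 3.3.

### 3.2. Fixing the dynamics in the basin

All critical points of $f$ lie in $J_f$. Otherwise $f$ has an attracting cycle, or a critical point in a strictly preperiodic preimage of a Siegel disk. Standard quasiconformal surgery [BF14] then varies the multiplier, or the position of the critical value, holomorphically. This gives a non-constant holomorphic disk in $\mathcal C_1$ through $f$, contrary to extremality. In particular, $|\lambda(f)|=1$.

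Let $k\ge1$ be the largest integer such that $f$ is a limit of maps $g$ with $|\lambda|<1$ for which $A(g)$ contains $k$ of the marked values $v_j$. Suppose that $f\notin\overline{\mathcal H}$, so that $k<d-1$. Let $N$ be any sufficiently small closed ball around $f$. On $N$ we have $\lambda\ne0$, and $A(g)$ contains at most $k$ of the values $v_j$.

Take $g_0\in N$ with, say, $v_1,\dots,v_k\in A(g_0)$. Let $\mathcal L(g_0)$ be the set of $g\in N$ with $\lambda(g)=\lambda(g_0)$ that admit a conformal conjugacy $h_g:A(g_0)\to A(g)$ respecting $v_1,\dots,v_k$.

**Lemma 3.4.** *The set $\mathcal L(g_0)$ is compact, and $h_g$ is unique and continuous in $g$. Near each of its points interior to $N$, the set $\mathcal L(g_0)$ contains an analytic set through that point given by $k$ equations. Along holomorphic curves in this analytic set, $h_g$ depends holomorphically on $g$.*

*Proof.* Let $\kappa_g=\lim\lambda^{-n}g^n$ be the Koenigs function. We may assume that $\kappa_{g_0}(v_1)\ne0$. The relation $\kappa_g\circ h_g=h_g'(0)\kappa_{g_0}$, evaluated at $v_1$, gives uniqueness.

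Let $g$ be a limit point of $\mathcal L(g_0)$. The corresponding conjugacies have a univalent limit. Its image is an invariant neighborhood of $0$ that is a component of its own preimage, so it is $A(g)$. This gives compactness and continuity.

Now normalize the Koenigs functions by $\kappa(v_1)=1$. Near $g\in\mathcal L(g_0)$, require that $\lambda,\kappa(v_2),\dots,\kappa(v_k)$ remain constant, and let $\tilde g$ be a nearby solution. Let $A_r$ be the component of $\{|\kappa|<r\}$ containing $0$, where $r$ is large and generic.

The critical values of $\kappa:A_r\to D(0,r)$ have the form $\lambda^{-m}\kappa(v_j)$ with $j\le k$. So these branched coverings for $g$ and $\tilde g$ are close and have the same critical values. They therefore differ by a conformal map close to the identity. This map conjugates the dynamics, respects $v_1,\dots,v_k$, and varies holomorphically along curves. Neither basin contains further critical values, so successive lifting extends the map to $A(g)$. ∎

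Given $g_1\in\mathcal L(g_0)$, an index $i>k$, and a large integer $I$, put
$$\Gamma=\{g\in\mathcal L(g_0):\ g^I(v_j(g))=g_1^I(v_j(g_1))\text{ for all }j>k,\ j\ne i\}.$$
We have imposed $d-2$ equations in all. Hence $\Gamma$ contains a holomorphic curve through each of its points interior to $N$, and the maximum principle holds on $\Gamma$. Also, $G_g(z)-\log^+|z|$ is uniformly bounded for $g\in N$, so
$$G_g(v_j(g))=G_{g_1}(v_j(g_1))+O(d^{-I})\qquad(g\in\Gamma,\ j\ne i).\tag{3.1}$$

Put $\mathcal G(g)=\sum_jG_g(v_j)$. Since $f$ is extreme, there are a polynomial $\Pi$ and $\varepsilon>0$ with
$$\Pi(f)=1,\qquad|\Pi|<1/4\ \text{ on }\ \partial N\cap\{|\lambda|\le1,\ \mathcal G\le2\varepsilon\}.\tag{3.2}$$

**Lemma 3.5.** *There are $g_n\to f$ with connected Julia sets such that, after renumbering, $v_1,\dots,v_k\in A(g_n)$.*

*Proof.* Take $g_0$ close to $f$, and maximize $\chi=|\Pi|+\delta|c|^2-M\mathcal G$ on $\mathcal L(g_0)$. Here $\delta>0$ is small and $M$ is large, both chosen before $g_0$. By (3.2), a maximum point $g_1$ is interior to $N$.

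Suppose that some $v_i(g_1)$ escapes. Then $G_g(v_i)$ is pluriharmonic on a closed ball $N'\subset N$ of radius $r$ around $g_1$. Apply the maximum principle on $\Gamma\cap N'$ to
$$|\Pi|+\delta|c|^2-\delta|c-c(g_1)|^2-MG_g(v_i).$$
By (3.1), some point of $\Gamma\cap\partial N'$ has $\chi\ge\chi(g_1)+\delta r^2-O(d^{-I})$. This is impossible for large $I$. Hence $g_1\in\mathcal C$. Now let $N$ shrink to $f$. ∎

### 3.3. Capturing one more critical value

Let $X$ be a Hausdorff limit of the sets $\overline{A(g_n)}$.

**Lemma 3.6.** *We have $v_i(f)\in X$ for some $i>k$.*

*Proof.* Suppose not. Let $Y$ be the union of $X$ and its bounded complementary components. It is an invariant continuum containing $0$ and a critical point. The added components lie in the Fatou set, so $v_i(f)\notin Y$ for $i>k$. Choose a Jordan domain $D\supset Y$ whose closure avoids these values. Let $D_1$ be the component of $f^{-1}(D)$ containing $Y$.

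For large $n$, all critical values of $g_n$ in $D$ lie in the simply connected domain $A(g_n)$. Hence, in the corresponding component of $g_n^{-1}(D)$, the preimage of $A(g_n)$ is connected and equals $A(g_n)$. In the limit, $f^{-1}(X)\cap D_1=X$, and therefore $f^{-1}(Y)\cap D_1=Y$.

By (P1), $Y$ is the filled Julia set of a polynomial-like restriction of $f$. Its degree is $\deg(g_n|A(g_n))<d$. This restriction persists for $g_n$, with modulus bounded below and with filled Julia set $\overline{A(g_n)}$. In particular, $\partial A(g_n)$ contains no critical points, and its periodic points are repelling.

Some limb in (P2) contains a critical point. At least two rays land at its root, hence at every image of its root. By (P2), this orbit visits the finitely many roots of critical limbs infinitely often. Thus there is a periodic cycle of non-trivial limbs, and (P3) bounds its period independently of $n$. So one fixed pair of periodic rays lands together for infinitely many $g_n$. Since $f$ has no parabolic cycles, these rays land at a common repelling point of $f$. This contradicts $f\in Z$. ∎

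*Proof of Proposition 3.3.* Put $v=v_i$, with $i$ from Lemma 3.6. Choose $a_n\in A(g_n)$ with $a_n-v(g_n)\to0$. If $v(f)\ne0$, put $b_n=0$. Otherwise, let $b_n$ be a critical point in $A(g_n)$. Fix a small ball $N$. Then $|v(g)-h_g(b_n)|$ is bounded below on $\mathcal L(g_n)$, uniformly in $n$.

For $g\in\mathcal L(g_n)$ we have $v(g)\notin A(g)$. Using one branch of $\log(v(g)-z)$ on $A(g)$, define
$$\Phi_n(g)=\log\bigl(v(g)-h_g(a_n)\bigr)-\log\bigl(v(g)-h_g(b_n)\bigr).$$
This function is single-valued and continuous, and it is holomorphic along the curves of Lemma 3.4. It satisfies $\operatorname{Re}\Phi_n\le C-1$ and $\Phi_n(g_n)\to\infty$.

The functions $\Phi_n$ are uniformly bounded where $G_g(v)\ge\varepsilon$. Indeed, for such $g$, a path from $v$ to infinity avoids a neighborhood of $K_g$. This gives a branch of $\log(v-z)$ that is bounded on the filled Julia sets of all nearby maps. The bound follows by compactness.

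Thus $\psi_n=\operatorname{Re}(C-\Phi_n)^{-1}$ is positive, is uniformly bounded below where $G_g(v)\ge\varepsilon$, and tends to $0$ at $g_n$. Take $\Gamma$ through $g_n$ with $I$ large. By (3.1) and (3.2), there is $M$ independent of $n$ such that $|\Pi|-M\psi_n<1/4$ on $\Gamma\cap\partial N$. At $g_n$ this function tends to $1$, contradicting the maximum principle. ∎

### 3.4. The hull

*Proof of part (2) of the Main Theorem.* Necessity follows from Theorem A, the polynomial convexity of $\mathcal C$, and Lemma 3.1.

Conversely, let $f\in Z$ have no parabolic cycles. It has $d$ distinct fixed points and only $d-1$ fixed rays. A repelling fixed point without a fixed ray would be a cutpoint. So $f$ has a non-repelling fixed point, and we may assume that $f\in Z\cap\mathcal C_1$.

Suppose that $|\Pi(f)|>1\ge\max_{\overline{\mathcal H}}|\Pi|$ for some polynomial $\Pi$. Scale the discriminants so that $|\Delta_n|\le1$ on an open ball containing $\mathcal C$. For sufficiently small $\varepsilon_n>0$, the function
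$$u=\log|\Pi|+\sum_n\varepsilon_n\log|\Delta_n|$$
is plurisubharmonic on this ball, and $u(f)>0$.

Let $f_1$ maximize $u+\delta|c|^2$ on $Z\cap\mathcal C_1$, with $\delta>0$ so small that $u(f_1)>0$. Then $f_1\notin\overline{\mathcal H}$, and $f_1$ has no parabolic cycles. The plurisubharmonic function $u+\delta|c|^2-\delta|c-c(f_1)|^2$ has a strict maximum on $Z\cap\mathcal C_1$ at $f_1$.

Plurisubharmonic and polynomial hulls in a ball coincide [Sto07]. So $f_1$ is not in the hull of any compact subset of $(Z\cap\mathcal C_1)\setminus\{f_1\}$. By Lemma 3.1, $f_1$ is extreme. This contradicts Proposition 3.3. ∎

*Proof of Corollary 1.2.* Necessity is Theorem A. For sufficiency, note that $f$ has no parabolic cycles. Part (2) gives a probability measure on $\overline{\mathrm{PHD}}_d$ that represents evaluation of polynomial functions at $f$.

Write the inverse Böttcher map of $g$ as $w+\sum_{n\ge1}b_n(g)w^{-n}$. The $b_n$ are polynomial functions that determine $g$, and $\operatorname{area}K_g=\pi(1-\sum n|b_n(g)|^2)$. Hence the mean of $\sum n|b_n(g)-b_n(f)|^2$ is at most $\operatorname{area}(K_f)/\pi=0$. So the measure is concentrated at $f$. ∎

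## 4. Flat limits

From now on, $f$ is a polynomial of degree $d\ge2$ with an invariant line field $\mu$ on $J_f$. We seek a contradiction.

### 4.1. Flat functions

Call a map $\zeta\mapsto a\zeta+b$ *real-affine* if $a\in\mathbb R\setminus\{0\}$ and $b\in\mathbb C$.

**Definition 4.1.** A sequence of charts $(w_n,r_n)$ is *flat* on a domain $D$ if $\mu$, read in these charts, converges in $L^1_{\rm loc}(D)$ to a constant of modulus one. The iterates $f^{k_n}$ *have a limit* on $D$ if, for some affine normalizations $\alpha_n$, the maps $\alpha_n\circ f^{k_n}(w_n+r_n\zeta)$ converge locally uniformly to a non-constant function. A non-constant holomorphic function $F$ is *flat* if every conformal germ $T$ with $F\circ T=F$ is real-affine.

**Lemma 4.2.** *Consider charts flat on $D$. Suppose that $f^{a_n}\circ\gamma_n=f^{b_n}$ with $a_n,b_n\ge0$, and that the $\gamma_n$ converge in these charts to a non-constant map $\gamma$ from a subdomain of $D$ into $D$. Then $\gamma$ is real-affine. Consequently, every limit of iterates on a subdomain of $D$ is flat.*

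*Proof.* The maps $\gamma_n$ preserve $\mu$. So $\gamma$ preserves a constant line field, and $\gamma'$ is real, hence constant. If $F$ is a limit of iterates, then a germ $T$ with $F\circ T=F$ between non-critical points is a limit of such maps $\gamma_n$. ∎

**Lemma 4.3.** *Let $F_n$ be flat on $D(0,R_n)$, where $R_n\to\infty$. Suppose that $F_n$ is at most $2$-valent on $D(0,2)$, that $F_n(0)=0$, and that $\max_{|\zeta|\le1}|F_n|=1$. Then a subsequence converges on $\mathbb C$. Up to affine changes in the source and target, the limit is $\zeta$, $\zeta^2$, $e^\zeta$ or $\cos\zeta$.*

*Proof.* By (N1), we may assume convergence on $D(0,2)$. So all $F_n$ are univalent on a fixed disk $B\subset D(0,2)$.

Fix $R\ge2$, and let $n$ be large. Any two non-critical points of one fiber in $D(0,R)$ are related by a real-affine $T$ with $F_n\circ T=F_n$. If $|T'|\le1/2$, then $T$ contracts $D(0,3R)$ into itself, which forces $F_n$ to be constant. Hence $1/2<|T'|<2$. Distinct maps $T$ give disjoint disks $T(B)\subset D(0,10R)$, because these are images of distinct inverse branches on $F_n(B)$. By area, the valence on $D(0,R)$ is bounded. So (N1) gives an entire flat limit $F$.

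The real-affine symmetries of $F$ form a discrete group. They have the form $\pm\zeta+b$, since none is a contraction. By Liouville's theorem, the translations in this group have rank at most one. The function $F$ induces an injection of the quotient, which is $\mathbb C$ or $\mathbb C\setminus\{0\}$, into $\mathbb C$. The list follows. ∎

### 4.2. Propagation of convergence

**Lemma 4.4.** *Consider charts flat on $D$, and let $j_n\le k_n$. Suppose that $f^{j_n}$ has a limit $U$ on $D$, and that $f^{k_n}$ has a limit $F$ near a point $\zeta_0\in D$. Suppose also that, in the normalization defining $F$, the critical values of $f^{k_n-j_n}$ accumulate only on a closed countable set $V$. Then $f^{k_n}$ has a limit on $D$.*

*Proof.* The normalized polynomials $f^{k_n-j_n}$ converge near $U(\zeta_0)$. Let $P$ and $\Omega$ be as in (N2). Let $W$ be the component of $U^{-1}(\Omega)$ containing $\zeta_0$. The convergence extends to $W$, with flat limit $F=P\circ U$.

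Suppose that $W\ne D$. The set $\mathbb C\setminus\Omega$ has no bounded components, and $U$ is open. So $D\setminus W$ contains a non-degenerate continuum in every neighborhood of every point of $\partial W\cap D$. In particular, $\partial W\cap D$ has no isolated points.

Call $\xi\in\partial W\cap D$ *good* if $U'(\xi)\ne0$ and $F$ has a cluster value at $\xi$ in $\mathbb C\setminus V$. We claim that good points are dense in $\partial W\cap D$.

Otherwise, fix $a\notin V$. In a small disk $B$ around a suitable boundary point, $u=1/(F-a)$ is bounded on $W\cap B$. Its cluster values on $\partial W\cap B$ lie in a bounded countable set $\{e_i\}$. Extend $\sum2^{-i}\log|u-e_i|$ by $-\infty$ to $B\setminus W$. The extension is subharmonic and not identically $-\infty$. Thus $B\setminus W$ is polar, although it contains a continuum. This proves the claim.

Fix an inverse branch $g_0:D_0\to W$ of $F$ on a small disk $D_0\Subset\mathbb C\setminus V$. Let $\xi$ be good. Near the corresponding cluster value, there are inverse branches of $P$ whose values approach $U(\xi)\in\partial\Omega$. By Koebe's theorems, they tend to the constant $U(\xi)$, and so do their continuations along any fixed path in $\mathbb C\setminus V$.

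Compose them with the local inverse of $U$ at $\xi$. We obtain inverse branches $g_i:D_0\to W$ of $F$ that tend to $\xi$. Along any given path in $\mathbb C\setminus V$, they continue within $W$ for all large $i$. By flatness, $g_i=T_i\circ g_0$ with $T_i$ real-affine. For large $i$, the $T_i$ are contractions whose fixed points tend to $\xi$.

It follows that $g_0=T_i^{-1}\circ g_i$ continues along every path in $\mathbb C\setminus V$. Its monodromy group $\Lambda$ consists of real-affine maps, again by flatness. Distinct elements of $\Lambda$ send $g_0(D_0)$ to disjoint sets, because the corresponding continuations of $g_i$ are distinct inverse branches of $F$. Moreover, $T_i\in\Lambda$. Indeed, a generic path in $W$ from $g_0(z)$ to $g_i(z)$ projects to a loop with this monodromy.

Two different good points now give two contractions in $\Lambda$ with different fixed points. Their commutator is a non-trivial translation. Its conjugates by powers of a contraction are arbitrarily short translations. This contradicts the disjointness above. ∎

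**Proposition 4.5.** *Let the charts $(w_n,r_n)$ be flat on $D\supset D(0,2\rho)$. Let $0\le k_n-j_n\le Cm_n$, where $m_n\ge1$. Assume that:*

1. *$f^{j_n}$ has a limit on $D$;*
2. *$f^{k_n+m_n}$ is at most $2$-valent on $D(w_n,2\rho|r_n|)$;*
3. *the points*
$$x_k=\Bigl(f^k(w_n),\ \max_{|z-w_n|\le\rho|r_n|}|f^k(z)-f^k(w_n)|\Bigr),\qquad k_n\le k<k_n+m_n,$$
*have bounded multiplicity.*

*Then a subsequence of $f^{k_n}$ has a limit on $D$.*

*Proof.* The set $V_n$ of critical values of $f^{k_n+m_n-j_n}$ has $O(m_n)$ points, and it contains the critical values of all lower iterates. Corollary 2.2 selects times $k_n'\in[k_n,k_n+m_n)$. By (2) and (N1), $f^{k_n'}$ has a limit near $0$ in the target charts $x_{k_n'}$. By Lemma 4.4, it has a limit on $D$. So it has bounded valence on compact subsets of $D$. The same then holds for $f^{k_n}$, and (N1) applies. ∎

## 5. Iterates close to the identity

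The goal of this section is the following statement.

**Proposition 5.1.** *In flat charts, iterates $f^{k_n}$ and $f^{k_n'}$ with $k_n<k_n'$ cannot have the same limit under the same normalizations.*

Call a point $w$ *$(\varepsilon,\rho)$-flat* if, for some constant $e$ with $|e|=1$, the mean of $|\mu-e|$ over $D(w,r)$ is at most $\varepsilon$ for all $r\le\rho$. Call $q\ge1$ an *$\varepsilon$-return* of $w$ if
$$\tau=f^q(w)-w\ne0\qquad\text{and}\qquad|(f^q)'-1|\le\varepsilon\ \text{ on }D(w,100|\tau|).$$
Throughout, $\varepsilon\le10^{-3}$. Put $p=f^q$, $w_j=f^j(w)$ and $\tau_j=w_{j+q}-w_j$. Write $\gamma$ for $p$ read in the chart $(w,\tau)$, so that $\gamma$ is close to $\zeta+1$. In this chart, put $D_r=D(0,r)$.

### 5.1. Closer returns

**Lemma 5.2.** *Let $q$ be an $\varepsilon$-return, let $j<j'$, and let $f^{j'}$ be univalent on $D_{44}$. If $|w_j-w_{j'}|\le\max(|\tau_j|,|\tau_{j'}|)/200$, then $|w_{j'-j}-w|\le|\tau|/100$.*

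*Proof.* For $i=j,j'$ we have $p\circ f^i=f^i\circ\gamma$. By Koebe's distortion theorem, $p(z)-z$ differs from $\tau_i$ by at most $|\tau_i|/100$ on $D(w_i,|\tau_i|/199)$. So $\tau_j$ and $\tau_{j'}$ are nearly equal. Koebe's theorem now gives $f^{j'}(D_3)\subset f^j(D_7)$. Thus there is $\theta:D_3\to D_7$ with $f^j\circ\theta=f^{j'}$ and $|\theta(0)|\le1/100$.

Near $0$ we have $f^j\circ\theta\circ\gamma=f^{j'+q}=f^j\circ\gamma\circ\theta$. By univalence, $\theta$ commutes with $\gamma$. Hence any identity $f^{i+q}\circ\theta=f^{i'+q}$ implies $f^i\circ\theta\circ\gamma=f^{i'}\circ\gamma$, and so $f^i\circ\theta=f^{i'}$.

Compose $f^j\circ\theta=f^{j'}$ with an iterate to make the exponent on the left divisible by $q$. Then lower it by $q$ repeatedly. We get $\theta=f^{j'-j}$. ∎

**Lemma 5.3.** *There is $\varepsilon_1\in(0,10^{-3}]$ with the following property. Let $q$ be an $\varepsilon_1$-return of an $(\varepsilon_1,100|\tau|)$-flat point $w$. Then there is a least $Q\ge1$ with $|w_Q-w|\le|\tau|/100$, and $f^Q$ is univalent on $D_{50}$.*

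*Proof.* Take a sequence of counterexamples with $\varepsilon_1\to0$, and omit its index. The charts $(w,\tau)$ are flat on $D_{100}$, and $\gamma\to\zeta+1$ there. Put $Q=\infty$ if there is no closer return.

Since $w\in J_f$, there is a first $k$ such that $f^k$ is not univalent on $D_{50}$. Then $q<k\le Q$. Since $f^{j+q}=f^j\circ\gamma$, all $f^j$ with $j<k+5q$ are univalent on $D_{44}$.

*Step 1: counting.* By Lemma 5.2, if two of the disks $D(w_j,|\tau_j|/400)$ with $j<k+5q$ meet, then their indices differ by at least $Q$. So these disks have bounded overlap, and the points $(w_j,|\tau_j|)$ have bounded multiplicity.

For $j<k$, let $H_j|\tau_j|$ be the radius of univalence of $p$ at $w_j$. By Koebe's theorem, Lemma 2.3 applies to the points $(w_j,H_j|\tau_j|)$. Thus they lie in $Cq$ unit balls. By comparing areas, the sum of $H_j^{-2}$ over the indices in one ball is bounded. Hence $\sum_{j<k}H_j^{-2}\le Cq$. We can therefore choose $0\le r<q$ with
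$$\sum_{j<k,\ j\equiv r\ (\mathrm{mod}\ q)}H_j^{-2}\le C.\tag{5.1}$$

Put $\mathcal R(L,h)=\{|\operatorname{Re}\zeta|<L,\ |\operatorname{Im}\zeta|<h\}$. There are univalent maps $\phi\to\mathrm{id}$ on $\mathcal R(69,69)$ with $\phi(0)=0$ and $\gamma\circ\phi(\zeta)=\phi(\zeta+1)$. This is the usual construction of Fatou coordinates [Shi00]. One interpolates linearly between a vertical segment and its image, extends by the dynamics, and straightens the resulting small periodic Beltrami coefficient.

Put $\Psi_j=(f^j\circ\phi-w_j)/\tau_j$. Then $\Psi_j(0)=0$ and $\Psi_j(1)=1$. Up to an affine map, $\Psi_{j+q}(\zeta)$ equals $\Psi_j(\zeta+1)$. In Steps 2 and 3, we assume that $j<k$ and that $\Psi_j$ is univalent on $\mathcal R(L,h)$, where $60\le L,h\le65$.

*Step 2: if $H_j$ exceeds an absolute constant, then $\Psi_{j+q}$ is univalent on $\mathcal R(L,h-CH_j^{-3})$.*

Let $p_j$ be $p$ in the chart $(w_j,\tau_j)$. It is univalent on $D(0,H_j)$, and $p_j\circ\Psi_j(\zeta)=\Psi_j(\zeta+1)$. So it suffices to show that $|\Psi_j|<H_j/2$ on the smaller rectangle. By Koebe's theorem, $1+|p_j(z)|$ and $1+|z|$ are comparable for $|z|\le H_j/2$. Also, $|\Psi_j|\le C$ on $[-20,20]$.

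Suppose that $|\Psi_j|$ reaches $H_j/2$ in $\mathcal R(L,h')$, where $h'<h$. Enlarge $[-20,20]$ continuously through closed rectangles until this first happens, at a point with imaginary part $y$, $|y|<h'$. The values of $1+|\Psi_j|$ at its integer translates in that rectangle are comparable. So $|\Psi_j|\ge H_j/C$ at twenty consecutive translates $x_\nu+iy$ with $|x_\nu|\le10$.

We now use a classical argument on growth in several directions; compare [Hay94]. Consider the twenty disjoint columns of $\mathcal R(L,h)$ of width one centered at the $x_\nu$. In its column, the segment $[x_\nu,x_\nu+iy]$ has hyperbolic length at most $C+\log\frac1{h-|y|}$, for curvature $-1$.

The images of these segments cross every circle $|z|=t$ with $C\le t\le H_j/C$. Let $\delta_\nu$ be the distance from a crossing point to the boundary of the image of the column. The disks with these radii are disjoint, so $\sum\delta_\nu\le\pi t$. The hyperbolic density at the crossing is at least $1/(2\delta_\nu)$, and
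$$\sum_\nu\frac1{2\delta_\nu}\ge\frac{400}{2\pi t}.$$
Integration gives $\log\frac1{h-|y|}\ge\frac{10}\pi\log H_j-C$. Hence $h-h'\le CH_j^{-3}$.

*Step 3: in all cases, $\Psi_{j+q}$ is univalent on $\mathcal R(L-o(1),h-o(1))$.*

We may assume that the rectangles $\mathcal R(L,h)$ converge to a rectangle $\mathcal R$. Apply Proposition 4.5 to the times $j$ and $j+2q$, with $m=q$. Its third assumption holds by Step 1. It follows that $\Psi_j$ converges to a flat function $\Psi$ on $\mathcal R\cup(\mathcal R+2)$, univalent on $\mathcal R$. We must show that $\Psi$ is injective on $\mathcal R+1$.

Otherwise there are distinct $\zeta,\zeta'\in\mathcal R+1$ and a real $a$ with $0<|a|\le1$ such that
$$\Psi(\zeta+t)=\Psi(\zeta'+at)\tag{5.2}$$
for small $t$. By continuation, this holds for $t$ near $[-1,1]$. Relation (5.2) is a limit of exact relations for $\Psi_j$. Applying $p_j$ to those and passing to the limit gives $\Psi(\zeta+1+t)=\Psi(\zeta'+1+at)$ for small $t$.

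Comparison with (5.2) near $t=1$ shows that $\Psi$ is invariant under translation by $1-a\in[0,2]$. So $a=1$. But then (5.2) at $t=-1$ contradicts univalence on $\mathcal R$.

*Step 4: conclusion.* The map $\Psi_r$ is univalent on $\mathcal R(65,65)$. Follow the times $j=r,r+q,\dots$ until $k$ is reached or passed. Fix a large constant $H$. When $H_j>H$, use Step 2; by (5.1), the total loss is at most $C/H<1$. There are at most $CH^2$ other times, and there we use Step 3, with total loss $o(1)$.

Thus some $\Psi_j$ with $j\ge k$ is univalent on $\mathcal R(60,60)$. This contradicts the choice of $k$. ∎

### 5.2. Almost invariant curves

**Lemma 5.4.** *There is $\varepsilon_2>0$ with the following property. Let $q$ be a $10^{-3}$-return of an $(\varepsilon_2,\rho)$-flat point $w$, where $\rho\ge100|\tau|$. Suppose that $Q>q$, that $|w_Q-w|\le|\tau|/100$, and that $f^Q$ is univalent on $D_{50}$. Then $D(w,\rho)$ contains a disk of radius $\rho/80$ on which*
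$$G_f\le\max_{|z-w|\le4|\tau|}G_f(z).\tag{5.3}$$

*Proof. Step 1: a Jordan polygon.* Put $v(z)=p(z)-z$. For $0\le j<Q$, draw a directed segment from $w_j$ to $w_{(j+q)\bmod Q}$. Koebe's theorem on $D_{50}$ gives the following estimates.

- On $f^j(D_2)$ we have $|v'|\le1/10$, since $p'(f^j(\zeta))=\gamma'(\zeta)(f^j)'(\gamma(\zeta))/(f^j)'(\zeta)$.
- The vector of the $j$-th segment is within $0.03|\tau_j|$ of $\tau_j$. It equals $\tau_j$ if $j+q<Q$; otherwise use $w_{j+q}=f^{j+q-Q}(w_Q)$.

Hence the segment lies in $f^j(D_2)$. Along it, $v$ does not vanish and makes an angle less than $1/4$ with it.

The segments form closed directed polygons. Subdivide them at intersections and erase loops. This gives a directed Jordan polygon through $w$ that bounds a domain $\Omega$. By the maximum principle, $|v'|\le1/10$ on $\Omega$. Since $G_f\circ f^j\le G_f\circ f^Q$ and $f^Q(D_2)\subset D_4$, inequality (5.3) holds on $\partial\Omega$, hence on $\Omega$. It remains to find a large disk in $\Omega$.

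Along $\partial\Omega$, the field $v$ has the same winding number as the tangent. So it has exactly one zero in $\Omega$. Let $\Phi:D(0,1)\to\Omega$ be the Riemann map sending $0$ to this zero and $1$ to $w$. Then
$$v(\Phi(u))=\pm iu\,\Phi'(u)\chi(u),\qquad|\arg\chi|\le1/4.\tag{5.4}$$
Indeed, $\chi$ has no zeros, and its argument is bounded by the Schwarz–Christoffel formula. The estimate holds on the boundary, hence inside.

*Step 2: an estimate along the radius.* Put
$$\ell(t)=\int_t^1|\Phi'(u)|\,du,\qquad\delta(t)=(1-t)|\Phi'(t)|.$$
We claim that, for small $\varepsilon_2$,
$$t\ge\tfrac12,\quad\ell(t)\le\min(2\delta(t),\rho/10)\quad\Longrightarrow\quad t>\tfrac34,\quad-\delta'(t)>\tfrac12|\Phi'(t)|.\tag{5.5}$$

Take counterexamples with $\varepsilon_2\to0$, and work in the charts $(w,\delta(t))$. Put $u=1-(1-t)s$. As functions of $s$, the maps $\Phi(u)$ converge to a univalent map $\varphi$ with $|\varphi(1)|\le2$ and $|\varphi'(1)|=1$. Its domain is a disk or, if $t\to1$, the right half-plane. By (5.4), the fields $v/|v(\Phi(t))|$ converge on the image of $\varphi$ to a field $v_\infty$ with
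$$v_\infty\circ\varphi=\pm iu\,\varphi'\chi_\infty,\qquad|\arg\chi_\infty|\le1/4.\tag{5.6}$$

We show that $v_\infty(\zeta)=a\zeta+b$ with $a$ real. Let $\beta$ be the limit of $|v(\Phi(t))|/\delta(t)$.

- If $\beta=\infty$, then $v_\infty$ is constant, since $|v'|\le1/10$.
- If $0<\beta<\infty$, then $p$ converges to $\zeta+\beta v_\infty(\zeta)$. Apply Lemma 4.2 near $\varphi(1)$.
- If $\beta=0$, then suitable iterates of $p$ converge near $\varphi(1)$ to the flow of $v_\infty$ for small times. By Lemma 4.2, this flow is real-affine.

The charts are flat wherever needed, because $\ell(t)\le\rho/10$ and $|\tau|\le\rho/100$.

If $t\not\to1$, then $u$ vanishes inside the domain of $\varphi$. By (5.6), the derivative of $v_\infty$ at the corresponding zero is not real. So $t\to1$, and $u=1$ in (5.6). The Schwarz lemma gives
$$|\chi_\infty'/\chi_\infty|(s)\le\frac1{2\pi s}\qquad(s>0).\tag{5.7}$$

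Suppose that $a\ne0$. Then $v_\infty\circ\varphi$ is univalent and has no zeros. Its logarithm is univalent, with derivative $\pm ia/\chi_\infty$. By (5.7), $s/|\chi_\infty(s)|\to\infty$ as $s\to\infty$. So the image of the logarithm contains arbitrarily large disks, and its exponential is not injective. This contradiction shows that $a=0$.

Thus $\varphi'\chi_\infty$ is constant. By (5.7), the derivative of $s|\varphi'(s)|$ at $s=1$ is at least $1-1/(2\pi)>1/2$. This proves (5.5).

*Step 3: conclusion.* The interior angle of $\Omega$ at $w$ is $\alpha\pi$, where $|\alpha-1|\le1/(2\pi)$. So $\ell/\delta\to1/\alpha<2$ as $t\to1$. Now decrease $t$. By (5.5), as long as $\ell\le\rho/10$, the quantity $2\delta-\ell$ increases and $t$ stays above $3/4$. We therefore reach a point with $\ell=\rho/10$ and $\delta\ge\rho/20$. By Koebe's theorem, $\Omega$ contains $D(\Phi(t),\rho/80)$. ∎

*Proof of Proposition 5.1.* We first show that Lemma 5.3 can be iterated. Let $q$ be an $\varepsilon_1$-return of a non-periodic $(\varepsilon,100|\tau|)$-flat point. We claim that, for small $\varepsilon$, the time $Q$ is again an $\varepsilon_1$-return.

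As $\varepsilon\to0$, Lemma 4.2 shows that $f^q$ and $f^Q$ converge on $D_{10}$ to maps $a\zeta+1$ and $a'\zeta+b$. Here $|a-1|\le\varepsilon_1$ and $|b|\le1/100$. These maps commute, so $a'-1=(a-1)b$. The claim follows. Fix such an $\varepsilon\le\min(\varepsilon_1,\varepsilon_2,10^{-4})$.

Suppose that the proposition fails, with common limit $F$. In the target charts, $f^{k_n'-k_n}$ tends to the identity on a disk where $F$ has an inverse branch. There $\mu$ converges in $L^1$ to a continuous line field. Shrink the disk, take $n$ large, and apply the Hardy–Littlewood maximal inequality. We find a non-periodic $(\varepsilon,\rho)$-flat point $w$ for which $k_n'-k_n$ is an $\varepsilon_1$-return with $100|\tau|\le\rho$.

Iterating Lemma 5.3 gives returns of $w$ whose displacements tend to $0$. From the second one on, they are first return times to shrinking disks, so they increase strictly. Apply Lemma 5.4 to consecutive returns, with $\rho$ fixed. In the limit, $G_f$ vanishes on a disk of radius $\rho/80$ in $D(w,\rho)$.

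This disk lies in the Fatou set, where $\mu=0$. Since $80^{-2}>\varepsilon$, this contradicts the flatness of $w$. ∎

## 6. The description of the Main Cubioid

Choose a Lebesgue point $z_0$ of $\mu$ with $|\mu(z_0)|=1$ whose orbit $z_k=f^k(z_0)$ avoids the critical points. Any sequence of charts $(z_0,r_n)$ with positive $r_n\to0$ is flat on $\mathbb C$.

For $k\ge2$, let $\sigma_k$ be the largest number such that $f^k$ is at most $2$-valent on $D(z_0,2\sigma_k)$. These numbers decrease to $0$. Put
$$s_k=\max_{|z-z_0|\le\sigma_k}|f^k(z)-z_k|,\qquad F_k(\zeta)=\frac{f^k(z_0+\sigma_k\zeta)-z_k}{s_k}.$$
By (N1), the $F_k$ form a normal family on $D(0,2)$, with non-constant limits. We have
$$s_k\to0,\qquad\sigma_k\le C\sigma_{k+1}.\tag{6.1}$$
For the first statement, note that $J_f$ has density tending to $1$ in disks of radius comparable to $s_k$, while it is compact and nowhere dense. For the second, note that $f^{k+1}$ also has subsequential limits in the charts $(z_0,\sigma_k)$. They are flat, so their local degree at $0$ is at most $2$.

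**Lemma 6.1.** *Suppose that $j_n\to\infty$, $m_n\ge1$, $0\le k_n-j_n\le Cm_n$ and $\sigma_{j_n}\le C\sigma_{k_n+m_n}$. Then a subsequence of $f^{k_n}$ has a limit on $D(0,2)$ in the charts $(z_0,\sigma_{j_n})$.*

*Proof.* The first two assumptions of Proposition 4.5 hold. If the third fails, then arbitrarily many iterates, under one normalization, belong to a fixed compact family of non-constant functions. Two of them are then arbitrarily close, contrary to Proposition 5.1. ∎

Fix a large integer $R$, and then a much larger integer $K$. Let $m$ be the least positive integer such that $\sigma_{j_0+m}\le R^{-2}\sigma_{j_0}$ for some $j_0\ge K$. Fix such a $j_0$. By minimality and (6.1),
$$\sigma_j\le CR^2\sigma_{j+m}\qquad\text{for all }j\ge K.$$

Call a time $k$ *regular* if there is $j\ge K$ with $k-Rm\le j\le k$ and $\sigma_j\ge R\sigma_k$. For fixed $R$ and $K\to\infty$, Lemma 6.1 applies to regular times. So we can choose $K=K(R)\ge R$ such that every regular $F_k$ is within $1/R$, on $D(0,R)$, of a flat function normalized as in Lemma 4.3.

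**Lemma 6.2.** *Let $R\to\infty$, and let $k\le k'$ be regular times with $\sigma_k/\sigma_{k'}\to\theta<\infty$. In the charts $(z_k,s_k)$ and $(z_{k'},s_{k'})$, a subsequence of $f^{k'-k}$ converges on $\mathbb C$ to a polynomial $P$. Its critical points lie in $D(0,2)$, and $\theta/2\le\deg P\le2\theta$.*

*Proof.* By Lemma 4.3, $F_k$ and $F_{k'}$ converge to entire functions $F$ and $\widetilde F$. By the definition of $\sigma_k$, the largest disk around $0$ on which either is at most $2$-valent is $D(0,2)$. So both are of exponential or cosine type, with primitive periods of modulus between $2$ and $4$.

Write $F=ae^{\omega\zeta}+be^{-\omega\zeta}-a-b$, where $|\omega|\ge\pi/2$. Cauchy's estimates give $|a+b|\le8/\pi^2$ and $|a-b|\le2/\pi$. Hence the singular values $-a-b\pm2\sqrt{ab}$ of $F$ lie in $D(0,2)$.

The maps $f^{k'-k}$ converge on $F(\mathbb C)$, hence on $\mathbb C$ by the maximum principle. The limit satisfies $P(F(\zeta))=\widetilde F(\theta\zeta)$. So, up to affine changes, $P$ is a power map if $F$ is exponential, and a Chebyshev polynomial if $F$ is a cosine. In both cases, its critical points lie in the convex hull of the singular values of $F$. Its degree is the ratio of the periods of $F(\zeta)$ and $\widetilde F(\theta\zeta)$. ∎

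For a critical point $c$ of $f$, call $k$ a *$c$-time* if $|c-z_k|\le2s_k$. Call $k$ *critical* if it is a $c$-time for some $c$. Lemma 6.2 and (6.1) give the following fact.

$(*)$ *If $R\to\infty$, the times $k$ and $k+1$ are regular, and $|c-z_k|=O(s_k)$, then $k$ is eventually a $c$-time.*

**Lemma 6.3.** *Fix $M$. For large $R$, the following statements hold within any interval of regular times.*

1. *If $\sigma_k\ge3\sigma_{k'}$, then $[k,k')$ contains a critical time.*
2. *If $[k,k')$ contains three critical times, then $\sigma_k\ge2\sigma_{k'}$.*
3. *If $k$ and $k+p$ are $c$-times, where $p\ge1$, and $\sigma_k\le M\sigma_{k+2p+1}$, then $k+2p$ is a $c$-time.*

*Proof.* In each case, take counterexamples with $R\to\infty$.

(1) By (6.1), we may shorten the interval so that the ratio is bounded. The limit $P$ has degree at least $2$. So $f^{k'-k}$ has a critical point at bounded distance in the chart $(z_k,s_k)$. At some intermediate time, its image is a critical point of $f$. This image is at bounded distance in the corresponding chart, by Lemma 6.2. Now use $(*)$.

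(2) Otherwise $\deg P\le4$. But $P$ is a composition with three nonlinear factors.

(3) We first show that $s_k=O(s_{k+p})$. Otherwise, by Lemma 6.2, $f^p$ maps $D(z_k,3s_k)$ into a disk of radius $o(s_k)$ around $c$. Then $z_k$ lies in the Fatou set, which is false.

The limit of $f^p$ is a non-constant polynomial. So there is $u$ with $f^p(u)=c$ and $|u-z_k|=O(s_k)$. Since $k$ and $k+p$ are $c$-times, $|u-z_{k+p}|=O(s_{k+p})$. Applying Lemma 6.2 to the times $k+p$ and $k+2p$ gives $|c-z_{k+2p}|=O(s_{k+2p})$. Now use $(*)$. ∎

*Proof of Theorem 1.3.* Take $R$ large. Let $a$ be the first time with $\sigma_a\le\sigma_{j_0}/R$. Then $a\le j_0+m$, and all times in $[a,j_0+Rm]$ are regular. Let $b\le\infty$ be maximal such that all times in $[a,b]$ are regular.

Call $(k,k+p)$ a *pair of gap $p$* if both times lie in $[a,b]$ and are $c$-times for the same $c$. Since $\sigma_a/\sigma_{j_0+m}\ge R/C$, Lemma 6.3(1) and (6.1) give at least $d$ critical times in $[a,j_0+m]$. So this interval contains a pair of gap at most $m$.

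Given a pair $(k,k+p)$ with $k+2p+1\le b$, we construct another. If $[k,k+2p+1]$ contains a pair of smaller gap, take that pair. Otherwise this interval contains at most $4(d-1)$ critical times. By Lemma 6.3(1) and (6.1), the ratio $\sigma_k/\sigma_{k+2p+1}$ is then at most a constant $M$ independent of $R$. By Lemma 6.3(3), we can take $(k+p,k+2p)$.

In this process, the gap never increases. The starting time increases by at most $2m$ at each step, and it increases strictly unless the gap decreases. Thus every block of $3m$ consecutive times in $[j_0+m,b]$ contains a critical time.

Suppose that $b<\infty$, and put $j=b+1-Rm\ge K$. The interval $[j+m,b]$ contains at least $R/4$ critical times. By Lemma 6.3(2),
$$\sigma_j/\sigma_{b+1}\ge2^{R/12-2}\ge R.$$
So $b+1$ is regular, contrary to the choice of $b$.

Hence $b=\infty$, and the gap eventually stabilizes. For some $k$, $p$ and $c$, all the times $k+ip$ with $i\ge0$ are $c$-times. By (6.1), $z_{k+ip}\to c$. Thus $c$ is a periodic critical point, and $z_0$ lies in its basin. This contradicts $z_0\in J_f$. ∎

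*Proof of part (1) of the Main Theorem.* Theorem A gives $\overline{\mathrm{PHD}}_3\subset\mathrm{CU}$. Conversely, let $f\in\mathrm{CU}$. If $f$ has a non-repelling periodic point with multiplier different from $1$, then this point is unique, hence fixed; move it to $0$. Otherwise move any non-repelling fixed point to $0$.

Then $f\in\mathcal{CU}_\lambda$ for some $|\lambda|\le1$. If $f\notin\mathcal P_\lambda$, then $J_f$ carries an invariant line field by Theorem B. Theorem 1.3 excludes this. ∎
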